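# The 104 fake projective planes and their minimal fields of definition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kato proved that Mumford's fake projective plane is a component of a Shimura surface and is defined over $\mathbb Q(\zeta_7)$. We prove that every fake projective plane has a smallest field of definition, and we determine it. For Mumford's plane the field is $\mathbb Q(\sqrt{-7})$, and the model recovers Mumford's surface over $\mathbb Q_2$ itself. The Galois action also shows that the accepted list of 100 fake projective planes is incomplete: there are 104. We construct the missing lattices explicitly.

## 1. Introduction

A *fake projective plane* is a smooth complex projective surface $X\not\cong\mathbb P^2$ with the Betti numbers of $\mathbb P^2$. Its *field of moduli* $M(X)$ is the fixed field of $\{\sigma\in\operatorname{Aut}(\mathbb C):\sigma X\cong X\}$. Every field of definition contains $M(X)$. In general, a variety with automorphisms need not have a model over its field of moduli.

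### Previous results

Kato [Ka, Theorem 4.3] constructed a Shimura surface $\mathrm{Sh}_C$ over $\mathbb Q(\sqrt{-7})$ with three geometric components, defined over $\mathbb Q(\zeta_7)$. Each becomes isomorphic over $\mathbb Q_2(\zeta_7)$ to Mumford's surface $X_{\rm Mum}/\mathbb Q_2$ [Mu]. Kato and Ochiai [KO] treated two further planes and obtained the field $\mathbb Q(\sqrt{-3},\sqrt5)$.

Klingler [Kl] and Yeung [Ye] proved that all fake projective planes are arithmetic ball quotients. The classification of Prasad–Yeung [PY, PY2] and Cartwright–Steger [CS] lists 50 fundamental groups and 100 surfaces. Stover [St] showed that these surfaces fall into 46 classes under $\operatorname{Aut}(\mathbb C)$. Explicit equations, and with them fields of definition, are known for 15 of the 50 pairs; see [BK, BF, BM].

### New results

**Theorem A.** *There are exactly 104 fake projective planes, with 52 fundamental groups. The four planes missing from the list are Galois conjugates of the listed planes of type $\mathcal C_{10}$. Their fundamental groups are not commensurable with any of the 50 listed groups.*

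**Theorem B.** *Every fake projective plane $X$ has a model over $M(X)$, which is therefore its smallest field of definition. The fields that occur, and the number of planes for each, are as follows.*

| $M(X)$ | planes | $M(X)$ | planes |
|---|---|---|---|
| $\mathbb Q(\sqrt{-1})$ | 6 | $\mathbb Q(\sqrt5,\sqrt{-3})$ | 4 |
| $\mathbb Q(\sqrt{-2})$ | 12 | $\mathbb Q(\sqrt6,\sqrt{-3})$ | 4 |
| $\mathbb Q(\sqrt{-7})$ | 28 | $\mathbb Q(\sqrt7,\sqrt{-1})$ | 8 |
| $\mathbb Q(\sqrt{-15})$ | 30 | $\mathbb Q(\sqrt{-5+2\sqrt2})$ | 4 |
| $\mathbb Q(\sqrt{-23})$ | 4 | $\mathbb Q(\sqrt{-5-2\sqrt2})$ | 4 |

Proposition 5.1 says which plane has which field. In particular, the planes of [KO] descend to $\mathbb Q(\sqrt{-15})$. For Mumford's plane we obtain the optimal form of Kato's theorem.

**Theorem C.** *Let $K=\mathbb Q(\sqrt{-7})$. There is a geometrically connected Shimura surface whose canonical model $Y/K$ satisfies*
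$$Y\otimes_K\mathbb Q_2\cong X_{\rm Mum},\qquad Y\otimes_K\mathbb Q(\zeta_7)\cong \mathrm{Sh}_C .$$
*The second isomorphism is one of $K$-schemes. The field $K$ is the smallest field of definition of $Y_{\mathbb C}$, and $Y$ is its only $K$-model.*

The proofs use published computer calculations from [CS] and [St], stated in §2, which we have not repeated. The construction of the new planes in §4 does not depend on them.

The fact that Galois conjugation can change a lattice by moving its noncompact real place is due to Doi and Naganuma for curves; see [MSu] for the general case. Stover [St] first applied it to fake projective planes.

## 2. Notation and quoted results

### Arithmetic invariants

Let $B$ be the complex 2-ball. An arithmetic lattice $\Pi\subset \mathrm{PU}(2,1)$ comes from the following data:

- a CM field $\ell\subset\mathbb C$, with maximal real subfield $k$;
- a central simple $\ell$-algebra $D\subset M_3(\mathbb C)$ of degree 3;
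- an involution $*$ of $D$ of the second kind, of signature $(2,1)$ at the given real place of $k$ and definite at the others.

Put $G=\mathrm{SU}(D,*)$ and $\bar G=\mathrm{PU}(D,*)$. The commensurator of $\Pi$ is $\bar G(k)$, so $\Pi\subset\bar G(k)$. The algebra and the real place determine $G$ [PY, 1.2].

The lattice determines $D$ and its centre $\ell$ *as a subfield of $\mathbb C$*. Indeed, by Zariski density, $D$ is the $\mathbb Q$-span of any sufficiently small finite-index subgroup of the preimage of $\Pi$ in $\mathrm{SU}(2,1)$. By Mostow rigidity, $\ell\subset\mathbb C$ is thus an invariant of the abstract commensurability class. For $X=B/\Pi$ we write $\ell_X$ and $D_X$.

Since 3 is odd, every element of $\bar G(k)$ is represented by a unitary element of $D$. The reduced norm gives a homomorphism
$$\delta:\bar G(k)\to\ell^\times/\ell^{\times3},$$
and likewise a continuous homomorphism $\delta_v$ on $\bar G(k_v)$ for each finite place $v$. Recall that an element of $\ell$ which is a cube at every finite place is a cube.

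Throughout, $N$ is the normalizer of $\Pi$ in $\mathrm{PU}(2,1)$, and $A=N/\Pi=\operatorname{Aut}(X)$.

### The classification

**(F1)** [PY, PY2, CS] For a fake projective plane, $(k,\ell)$ is isomorphic to one of the pairs below. The algebra $D$ is a division algebra, ramified exactly at the two places $w,\bar w$ of $\ell$ above $p$. We name them so that $\operatorname{inv}_wD=1/3$.

| row | $k$ | $\ell$ | $p$ | groups | $F$ |
|---|---|---|---|---|---|
| $a=1$ | $\mathbb Q$ | $\mathbb Q(\sqrt{-1})$ | 5 | 3 | $\ell$ |
| $a=2$ | $\mathbb Q$ | $\mathbb Q(\sqrt{-2})$ | 3 | 3 | $\ell$ |
| $a=7$ | $\mathbb Q$ | $\mathbb Q(\sqrt{-7})$ | 2 | 13 | $\ell$ |
| $a=15$ | $\mathbb Q$ | $\mathbb Q(\sqrt{-15})$ | 2 | 10 | $\ell$ |
| $a=23$ | $\mathbb Q$ | $\mathbb Q(\sqrt{-23})$ | 2 | 2 | $\ell$ |
| $\mathcal C_2$ | $\mathbb Q(\sqrt5)$ | $k(\sqrt{-3})$ | 2 | 7 | $\mathbb Q(\sqrt{-15})$ |
| $\mathcal C_{10}$ | $\mathbb Q(\sqrt2)$ | $k(\sqrt{-5+2\sqrt2})$ | 2 | 2 | $\ell$ |
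| $\mathcal C_{18}$ | $\mathbb Q(\sqrt6)$ | $k(\sqrt{-3})$ | 3 | 5 | $\mathbb Q(\sqrt{-2})$ |
| $\mathcal C_{20}$ | $\mathbb Q(\sqrt7)$ | $k(\sqrt{-1})$ | 2 | 5 | $\mathbb Q(\sqrt{-7})$ |

The last column defines a subfield $F\subset\ell$ for later use. The field in row $\mathcal C_{10}$ has discriminant 1088. It is isomorphic to $\mathbb Q(\sqrt{-7+4\sqrt2})$, since $-7-4\sqrt2=(1+\sqrt2)^2(-5+2\sqrt2)$.

**(F2)** [CS] For each row, *with one real place of $k$ fixed as the noncompact place*, the column "groups" gives the number of fundamental groups of fake projective planes. Each group belongs to exactly two planes, which are complex conjugate. We call these groups and planes *listed*.

**(F3)** [St, Theorem 1.1] The 50 listed groups have pairwise non-isomorphic profinite completions, apart from four pairs:

- $(\mathcal C_2,\emptyset,(dD)_3X_3)$ and $(\mathcal C_2,\emptyset,(d^2D)_3X_3)$;
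- $(\mathcal C_{18},\{2\},(dD)_3)$ and $(\mathcal C_{18},\{2\},(d^2D)_3)$;
- two pairs formed by the four groups in the classes $(\mathcal C_{20},\{3+\})$ and $(\mathcal C_{20},\{3-\})$.

We call these eight groups, and their planes, *exceptional*. The labels are those of Cartwright and Steger, with $p$ omitted.

A *class* is given by a family of parahoric subgroups $P_v\subset G(k_v)$ normalized by $\Pi$. Put $\Lambda=G(k)\cap\prod P_v$, and let $\Gamma$ be its normalizer in $\mathrm{PU}(2,1)$. In the three classes labelled $\{2I\}$ one has $A=1$. In all other classes, $P_v$ is maximal and is the only parahoric subgroup normalized by $\Pi$ [PY, 1.7], so $N\subset\Gamma$.

**(F4)** We use these entries of the Cartwright–Steger tables, reproduced in [GKMS, Appendix].

1. $A$ is $1$, $C_3$, $C_3^2$ or $C_7\rtimes C_3$.
2. $A=C_3^2$ for exactly three groups, one in each of the classes $(\mathcal C_2,\emptyset)$, $(\mathcal C_2,\{3\})$, $(\mathcal C_{18},\emptyset)$. For these groups, $H_1(X,\mathbb Z)$ has order prime to 3.
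3. $[\Gamma:\Pi]=9$ in these three classes. The index is 3 in $(\mathcal C_{18},\{2\})$ and in row $a=15$. The only other class in rows $\mathcal C_2,\mathcal C_{18}$ is $(\mathcal C_{18},\{2I\})$.
4. If $A=C_3$, the 3-part of $H_1(X,\mathbb Z)$ is cyclic. It is trivial outside rows $\mathcal C_2,\mathcal C_{18}$ and the classes $(a=15,\{3\})$, $(a=15,\{3,5\})$.
5. The exceptional groups of row $\mathcal C_2$ have $A=C_3$ and $H_1=\mathbb Z/18$.

**(F5)** In rows $\mathcal C_2$ and $\mathcal C_{18}$, the group $V=\delta(\Gamma)$ has order 9. It consists of the classes whose norm to $k$ is a cube and whose valuations away from $w,\bar w$ are divisible by 3 ([BP, Proposition 2.9], [PY, 5.4], [PY2, A.6]). Thus $V=\langle\zeta_3,\alpha\rangle$, where respectively
$$\alpha=\frac{1+\sqrt{-15}}4,\qquad \alpha=\frac{1+\sqrt{-2}}{1-\sqrt{-2}} .$$

**Lemma 2.1.** *In rows $\mathcal C_2$ and $\mathcal C_{18}$, if $A\ne1$ then $\delta(N)=V$.*

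*Proof.* By (F4), $N=\Gamma$ unless $[\Gamma:\Pi]=9$ and $A=C_3$. In that case let $\Gamma_0=\Gamma\cap\ker\delta$, of index 9 in $\Gamma$. The group in the same class with automorphism group $C_3^2$ has no quotient of order 3. So it lies in $\Gamma_0$, and equals $\Gamma_0$ by comparing indices. Hence $\operatorname{Hom}(\Gamma_0,C_3)=0$.

Suppose $\delta(N)\neq V$. Since $[\Gamma:N]=3$, we get $N\supset\Gamma_0$. The map $N\to A$ then kills $\Gamma_0$, so $\Pi=\Gamma_0$. This is normal in $\Gamma$, a contradiction. ∎

## 3. Galois conjugation

Let $H=\operatorname{Res}_{k/\mathbb Q}\bar G$. An embedding $\iota:\ell\to\mathbb C$ identifies one simple factor of $H_{\mathbb C}$ with $(D\otimes_\iota\mathbb C)^\times/\mathbb C^\times\cong\mathrm{PGL}_3(\mathbb C)$. Let $\mu_\iota$ be the conjugacy class of the cocharacter $z\mapsto\operatorname{diag}(z,1,1)$ of that factor. Then $\mu_{\bar\iota}=\mu_\iota^{-1}$ and $\sigma\mu_\iota=\mu_{\sigma\iota}$. The classes $\mu_\iota$ are pairwise distinct.

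The Shimura datum $(H,B)$ has Hodge cocharacter $\mu_{\iota_0}^{e}$. Here $\iota_0$ is the inclusion of $\ell$, and the sign $e=\pm1$ depends only on conventions. So the tower $\mathrm{Sh}(H,B)$, with its $H(\mathbb A_f)$-action, has a canonical model over $\ell$ [De].

We use Langlands' conjugation theorem ([MSh]; see [Mi, II, Theorem 4.2]) in the following form.

> For $\sigma\in\operatorname{Aut}(\mathbb C)$ there is a Shimura datum $(H',B')$ such that $H'$ is the twist of $H$ by an $H$-torsor trivialized over $\mathbb A_f$, and the Hodge cocharacter of $B'$ is the $\sigma$-conjugate of that of $B$. There is an isomorphism $\sigma\mathrm{Sh}(H,B)\cong\mathrm{Sh}(H',B')$, equivariant for the resulting isomorphism $\theta:H(\mathbb A_f)\to H'(\mathbb A_f)$.

If $\sigma$ fixes $\ell$ pointwise, the canonical model lets us take $(H',B')=(H,B)$ and $\theta=\mathrm{id}$.

Let $r:\widehat\Pi\to H(\mathbb A_f)$ be the continuous extension of the inclusion of $\Pi$. We do not assume that $\Pi$ is a congruence subgroup.

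**Proposition 3.1.** *Let $X=B/\Pi$ with $\Pi$ torsion-free, cocompact and arithmetic, and let $\sigma\in\operatorname{Aut}(\mathbb C)$. Then $\sigma X=B'/\Pi'$ for an arithmetic group $\Pi'\subset H'(\mathbb Q)$, and:*

1. *Under the isomorphism $\widehat\Pi\cong\widehat{\Pi'}$ of étale fundamental groups, $r'$ is $H'(\mathbb A_f)$-conjugate to $\theta\circ r$.*
2. *$\ell_{\sigma X}=\sigma\ell_X$ and $D_{\sigma X}\cong D_X\otimes_{\ell,\sigma}\sigma\ell$.*
3. *$\delta(\Pi')=\sigma(\delta(\Pi))$.*
4. *$\Pi$ normalizes a hyperspecial subgroup at $v$ if and only if $\Pi'$ does so at $\sigma v$.*

*Proof.* Choose a compact open subgroup $U\supset\Pi$ of $H(\mathbb A_f)$ and a neat open normal subgroup $U_1\subset U$. Put $\Pi_1=\Pi\cap U_1$ and $X_1=B/\Pi_1$. The map $X_1\to\mathrm{Sh}_{U_1}$, $z\mapsto[z,1]$, is finite étale. The pullback of the $U_1$-torsor $\mathrm{Sh}\to\mathrm{Sh}_{U_1}$ has monodromy $r|_{\widehat\Pi_1}$.

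Apply $\sigma$. Then $\sigma X_1$ is finite étale over $\mathrm{Sh}_{\theta U_1}(H',B')$, so it is $B'/\Pi_1'$ with $\Pi_1'$ arithmetic. The group $\Pi'$ normalizes $\Pi_1'$, so it lies in $H'(\mathbb Q)$. Comparing the monodromy of the torsors shows that a conjugate of $r'$ agrees with $\theta r$ on $\widehat\Pi_1$. This subgroup is normal, and its image has trivial centralizer by Zariski density. So the two homomorphisms agree on $\widehat\Pi$. This proves (1).

The group $H$ is the group of $\ell$-linear automorphisms of $(D,*)$. Hence $H'$ belongs to a twisted $\ell$-algebra with involution $(D',*')$, and $\theta$ comes from an $\ell\otimes\mathbb A_f$-linear isomorphism $D\otimes\mathbb A_f\cong D'\otimes\mathbb A_f$. Since $\ell$ is totally complex, the Albert–Brauer–Hasse–Noether theorem gives $D'\cong D$. The Hodge cocharacter of $B'$ is $\mu_{\sigma\iota_0}^e$. Therefore the holomorphic identification of $B'$ with the standard ball is the one obtained by embedding $\ell$ through $\sigma\iota_0$. This proves (2).

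Finally, $\theta$ respects the places of $k$, hyperspecial subgroups and the maps $\delta_v$. The group $\delta(\Pi)$ is finite and is determined by its image in the product of the local groups. So (3) and (4) follow from (1). ∎

The proposition also holds when $D$ is a matrix algebra. It shows that whether an abstract triple $(k,\ell,D)$ carries a fake projective plane does not depend on the real place. So the exclusions behind (F1) hold for every choice of that place.

## 4. The four missing planes

*Proof of Theorem A.* In every row except $\mathcal C_{10}$, the field $\ell$ is Galois over $\mathbb Q$, so it has a single image in $\mathbb C$. There are then two possibilities for $(\ell_X,D_X)$, exchanged by complex conjugation. Thus the choice of real place in (F2) loses nothing. These eight rows give 48 groups and 96 planes.

In row $\mathcal C_{10}$ the field has two images in $\mathbb C$,
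$$\ell_\pm=\mathbb Q\Bigl(\sqrt{-5\pm2\sqrt2}\Bigr),$$
one for each real place of $k$. They are distinct, because $(-5+2\sqrt2)(-5-2\sqrt2)=17$ is not a square in $\mathbb Q(\sqrt2)$.

Choose $\sigma$ with $\sigma\sqrt2=-\sqrt2$. Conjugation preserves Betti numbers and ampleness of the canonical class, so it permutes the fake projective planes. By Proposition 3.1(2), it gives a bijection between those with $\ell_X=\ell_+$ and those with $\ell_X=\ell_-$. By (F2), one of these sets consists of the four listed planes. So the other also has four elements.

The planes in the second set have a field $\ell_X$ different from that of every listed plane, so their groups are not commensurable with any listed group. Complex conjugation exchanges $w$ and $\bar w$, so it fixes none of them. By Mostow rigidity they have exactly two fundamental groups. ∎

### A direct construction

We now construct all four groups of type $\mathcal C_{10}$ without Shimura varieties. This is the construction of [PY, §9], carried out at both real places.

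Let $k=\mathbb Q(s)$ with $s^2=2$, and let $\ell=k(u)$ with $u^2-(1+s)u+2=0$. The discriminant $2s-5$ generates a prime $\mathfrak q$ of norm 17. The element $b=u/s$ satisfies $b\bar b=1$. It has valuations $1$ and $-1$ at the two places above 2 and is a unit elsewhere.

Let $m=\ell(\eta)$ with $\eta^3-3\eta+1=0$, and let $\phi\in\operatorname{Gal}(m/\ell)$ send $\eta$ to $\eta^2-2$. Define
$$D=m\oplus mj\oplus mj^2,\qquad j^3=b,\qquad jx=\phi(x)j\quad(x\in m).$$
The places above 2 are inert in $m$, so $D$ has invariants $1/3$ and $-1/3$ there. It splits at all places prime to 6. There is only one place of $\ell$ above 3, so $D$ splits there too, by reciprocity.

The rules $x^\dagger=\bar x$ for $x\in m$ and $j^\dagger=j^{-1}$ define a positive involution. For $\varepsilon=\pm1$ put
$$t_\varepsilon=1+\varepsilon s+\eta,\qquad x^{*}=t_\varepsilon^{-1}x^\dagger t_\varepsilon,\qquad G_\varepsilon=\mathrm{SU}(D,*).$$
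The conjugates of $\eta$ are approximately $1.532$, $0.347$ and $-1.879$. Thus $G_\varepsilon$ is compact where $\varepsilon s=\sqrt2$, and is $\mathrm{SU}(2,1)$ where $\varepsilon s=-\sqrt2$.

Take a coherent family $(P_v)$ with $P_v=G_\varepsilon(k_v)$ at the place above 2, with $P_{\mathfrak q}$ of either of the two maximal types, and with $P_v$ hyperspecial elsewhere. This gives four cocompact lattices $\Lambda=G_\varepsilon(k)\cap\prod P_v$.

**They are torsion-free.** The proper subfields of $\ell$ are real, and $\ell$ is not Galois. So $\ell\cap\mathbb Q(\zeta_n)$ is real, and $[\ell(\zeta_n):\ell]$ is even for $n>2$. Such a field does not embed in $D$ over $\ell$. Also $\operatorname{Nrd}(-1)\neq1$.

**They have Euler characteristic 3.** Prasad's volume formula does not involve the choice of real place. By [PY, 2.4, 2.5, 8.2] it gives
$$\chi(\Lambda)=3\cdot\frac{1088^{5/2}\,\zeta_k(2)L_{\ell|k}(3)}{8\,(16\pi^5)^2}\cdot(2-1)^2(2+1)=3\cdot\frac13\cdot3=3 .$$

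**They have $b_1=0$,** by [Ro, Theorem 15.3.1], because they are congruence subgroups attached to a cubic division algebra.

So each $B/\Lambda$ is a fake projective plane. The field $\ell_X$ determines $\varepsilon$. For fixed $\varepsilon$, an isomorphism between the two lattices would come from a $k$-automorphism of $G_\varepsilon$, by Mostow rigidity. By strong approximation it would exchange the two types of $P_{\mathfrak q}$, which is impossible [PY, 2.2]. Hence the four groups are pairwise non-isomorphic, whereas the list has only two groups with $k=\mathbb Q(\sqrt2)$.

## 5. Fields of moduli

**Proposition 5.1.** *If $X$ is exceptional, then $M(X)=\ell_X$. Otherwise $M(X)$ is the subfield $F\subset\ell_X$ given in (F1).*

*Proof.* By Proposition 3.1(2), $\sigma$ preserves $(\ell_X,D_X)$ if and only if $\sigma\ell=\ell$ and $\sigma w=w$. This holds if and only if $\sigma$ fixes $F$ pointwise. Indeed, in the Galois rows, $F$ is the decomposition field of $w$. In row $\mathcal C_{10}$, the only nontrivial automorphism of $\ell$ is complex conjugation, and it moves $w$. Hence $M(X)\supset F$.

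Since $M(\sigma X)=\sigma M(X)$, we may assume that $X$ is listed. Let $\sigma$ fix $F$. Then $\sigma X$ is listed and has the same algebra and the same profinite fundamental group as $X$. The plane $\bar X$ has the opposite algebra. So (F3) gives $\sigma X\cong X$ if $X$ is not exceptional, and $[M(X):F]\le2$ if it is.

In the exceptional rows, $\ell$ is Galois over $\mathbb Q$ and quadratic over $F$. It therefore suffices to find, for each exceptional pair of groups, one plane with $M(X)\supset\ell$. Its Galois orbit then consists of all four planes of the pair. Let $\tau$ generate $\operatorname{Gal}(\ell/F)$; it is nontrivial on $k$.

*Row $\mathcal C_{20}$.* An exceptional group normalizes a hyperspecial subgroup at exactly one of the two places of $k$ above 3 ([PY2, A.8–A.9], [PY, 1.7]). Since $\tau$ exchanges these places, Proposition 3.1(4) gives $M(X)\supset\ell$.

In the other two rows, $\tau$ fixes $\alpha$ and inverts $\zeta_3$. So it exchanges the lines $L_\pm=\langle\alpha\zeta_3^{\pm1}\rangle$ of $V$. By Proposition 3.1(3), a plane with $\delta(\Pi)=L_\pm$ has $M(X)\supset\ell$, and must then be exceptional. We show that such a plane exists in each row.

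*Row $\mathcal C_{18}$.* The groups $\Gamma\cap\delta^{-1}(L_\pm)$ in the class $(\mathcal C_{18},\{2\})$ are fundamental groups of fake projective planes, by [PY2, A.6, proof of Proposition (ii)].

*Row $\mathcal C_2$.* Let $\Pi$ be exceptional. Its abelianization is $\mathbb Z/18$, so its pro-3 completion is $\mathbb Z/9$, by the Burnside basis theorem. Put $Q=N/\ker(\Pi\to\mathbb Z/9)$. This group has order 27, contains $C_9$, and maps onto $V$ by Lemma 2.1. So $Q$ is $C_9\times C_3$ or $C_9\rtimes C_3$. In either group the solutions of $x^3=1$ form a subgroup of order 9, and its image in $V$ is a line $L_0$.

Every nontrivial torsion element of $N$ has order 3, and so maps into $L_0$. Its image is nontrivial. To see this, represent it by $y\in D\setminus\ell$ with $y^3=c\in\ell$. Since $D$ is a division algebra, $T^3-c$ is the minimal polynomial of $y$, so $\operatorname{Nrd}(y)=c$ is not a cube. This argument applies in every row:
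$$\gamma\in\bar G(k)\text{ of order }3\quad\Longrightarrow\quad\delta(\gamma)\ne1.\tag{5.1}$$

Choose $L\in\{L_+,L_-\}$ different from $L_0$. Then $\Pi_L=N\cap\delta^{-1}(L)$ is torsion-free of index 3 in $N$, so it has Euler characteristic 3. It contains $\Pi\cap\ker\delta$, a normal subgroup of index 3 in $\Pi$. That subgroup has pro-3 completion $\mathbb Z/3$, hence finite abelianization. Thus $b_1(\Pi_L)=0$, and $B/\Pi_L$ is a fake projective plane with $\delta(\Pi_L)=L$. ∎

Together with (F2) and Theorem A, this gives the table in Theorem B.

## 6. Descent to the field of moduli

It remains to construct a model over $M=M(X)$. After conjugating, we may assume that $X$ is listed. By Proposition 5.1, $M\subset\ell$ and $[\ell:M]\le2$.

Being rigid, $X$ is defined over $\overline{\mathbb Q}$. Let $\Omega$ be the group of semilinear automorphisms of $X_{\overline{\mathbb Q}}$. There is an exact sequence of profinite groups
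$$1\to A\to\Omega\to\operatorname{Gal}(\overline{\mathbb Q}/M)\to1.\tag{6.1}$$
By Weil descent [We], $X$ has a model over $M$ if and only if (6.1) splits continuously.

If $A=1$, there is nothing to prove. If $A=C_7\rtimes C_3$, then $A$ has trivial centre, and $\operatorname{Aut}(A)=C_7\rtimes C_6$ contains a complement of order 2 to the inner automorphisms. Its preimage under the conjugation map $\Omega\to\operatorname{Aut}(A)$ is a closed complement to $A$.

From now on $A$ is $C_3$ or $C_3^2$. The class of (6.1) in $H^2(M,A)$ has odd order. By restriction and corestriction, it suffices to split (6.1) over $\ell$.

Let $\Omega_\ell$ be the preimage of $\operatorname{Gal}(\overline{\mathbb Q}/\ell)$. Let $\mathcal E$ be the profinite group of all lifts of elements of $\Omega_\ell$ to the universal pro-étale cover of $X_{\overline{\mathbb Q}}$. We have
$$1\to\widehat\Pi\to\mathcal E\to\Omega_\ell\to1,$$
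and $N\subset\mathcal E$ maps onto $A$.

**Lemma 6.1.** *For each finite place $v$ of $k$, the inclusion $N\to\bar G(k_v)$ extends to a continuous homomorphism $\rho_v:\mathcal E\to\bar G(k_v)$.*

*Proof.* An element $\omega\in\mathcal E$ gives an isomorphism $\sigma X\cong X$, where $\sigma\in\operatorname{Aut}(\mathbb C)$ fixes $\ell$. Up to an inner automorphism, conjugation by $\omega$ on $\widehat\Pi$ is the composite
$$\pi_1^{\text{ét}}(X)\cong\pi_1^{\text{ét}}(\sigma X)\cong\pi_1^{\text{ét}}(X).$$

Apply Proposition 3.1(1) with $H'=H$ and $\theta=\mathrm{id}$. The first map preserves $r$ up to conjugacy. The second is induced by an element of $\mathrm{PU}(2,1)$ conjugating $\Pi'$ to $\Pi$. That element lies in the commensurator $\bar G(k)$, so the second map also preserves $r$ up to conjugacy. Hence there is $\rho_v(\omega)\in\bar G(k_v)$ with
$$r_v(\omega x\omega^{-1})=\rho_v(\omega)\,r_v(x)\,\rho_v(\omega)^{-1}\qquad(x\in\widehat\Pi).$$

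This element is unique, because $r_v(\Pi)$ has trivial centralizer. Uniqueness shows that $\rho_v$ is a homomorphism extending the inclusion of $N$.

For continuity, choose finitely many $x_i\in\Pi$ whose adjoint actions span $\operatorname{End}(\mathfrak g)$, where $\mathfrak g=\operatorname{Lie}\bar G_{k_v}$. The displayed formula, applied to the $x_i$, shows that the action of $\rho_v(\omega)$ on $\operatorname{End}(\mathfrak g)$ is continuous in $\omega$. This action is a faithful algebraic representation of $\bar G$, so $\rho_v$ is continuous. ∎

**Lemma 6.2.** *Every homomorphism $N\to\mathbb F_3$ extends continuously to $\mathcal E$.*

*Proof.* Let $W\subset\operatorname{Hom}(N,\mathbb F_3)$ be the subspace of characters that extend.

The finite group $\delta(N)$ injects into $\prod_{v\in S}(\ell\otimes_k k_v)^\times/\text{cubes}$ for some finite set $S$. Every linear form on $\delta(N)$ extends to this finite $\mathbb F_3$-vector space. Composing with $(\delta_v\rho_v)_{v\in S}$ shows that $W$ contains all characters that factor through $\delta$.

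On the other hand, (F4) gives
$$\dim\operatorname{Hom}(N,\mathbb F_3)\le\dim\operatorname{Hom}(A,\mathbb F_3)+\dim\operatorname{Hom}(\Pi,\mathbb F_3)\le2.\tag{6.2}$$
In rows $\mathcal C_2$ and $\mathcal C_{18}$, Lemma 2.1 gives $\dim W\ge2$, and we are done.

In the other rows $A=C_3$. A generator acts trivially on $H^*(X,\mathbb Q)$, so it has Lefschetz number 3 and has a fixed point. Thus $N$ contains an element of order 3, and $\delta(N)\ne1$ by (5.1). If $H_1(X,\mathbb Z)$ has order prime to 3, the middle term of (6.2) is 1, and again we are done.

By (F4), only the classes $(a=15,\{3\})$ and $(a=15,\{3,5\})$ remain. Here $N=\Gamma$. The prime 3 ramifies in $\ell$, and the two classes have the same type of $P_3$, with reductive quotient $\mathrm{SL}_2(\mathbb F_3)$. (The other maximal type has quotient $\mathrm{SO}_3(\mathbb F_3)\cong S_4$. Its sign character would force $|H_1|$ to be even throughout the class, whereas the tables show a plane with $|H_1|$ odd in the class $\{3,5\}$.)

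Let $x$ be the vertex of the Bruhat–Tits tree fixed by $P_3$, and let $U$ be its stabilizer in $\bar G(\mathbb Q_3)$. The vertex corresponds to a hermitian lattice $\mathcal L$ such that $\mathcal L^\vee/\mathcal L$ is a symplectic plane over $\mathbb F_3$. Unitary scalars act on this plane by $\pm1$. So we obtain a character
$$\chi:U\to\mathrm{PSL}_2(\mathbb F_3)\cong A_4\to\mathbb F_3,$$
which is nontrivial on the image of $P_3$.

By strong approximation, $\Lambda$ is dense in $P_3$. So the compact group $\rho_3(\mathcal E)$ contains the image of $P_3$. A compact group fixes a point of the tree, and $x$ is the only point fixed by $P_3$. Therefore $\rho_3(\mathcal E)\subset U$, and $\chi|_N\in W$.

This character is nontrivial on the image of $\Lambda$, where $\delta$ is trivial. Since $\delta(N)\neq1$, we get $\dim W\ge2$, and (6.2) finishes the proof. ∎

*Proof of Theorem B.* Since $A$ is an $\mathbb F_3$-vector space, Lemma 6.2 extends $N\to A$ to a continuous homomorphism $\mathcal E\to A$. It kills $\Pi$, hence $\widehat\Pi$. So it induces a homomorphism $\Omega_\ell\to A$ which is the identity on $A$. Its kernel splits (6.1) over $\ell$. As noted above, (6.1) then splits over $M$. ∎

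## 7. Mumford's plane

*Proof of Theorem C.* Let $\mathbf G$ be Kato's group of unitary similitudes, with multiplier $c$, and let $C\subset\mathbf G(\mathbb A_f)$ be his level. By [Ka, Theorem 4.3 and its proof], the map $\vartheta=\operatorname{Nrd}/c$ identifies the set of geometric components of $\mathrm{Sh}_C$ with the ray class group
$$(\mathcal O_K/\sqrt{-7})^\times/\{\pm1\}=\mathbb F_7^\times/\{\pm1\}.$$
The scheme of components is $\operatorname{Spec}\mathbb Q(\zeta_7)$.

Let $z\in\mathbb Z_7^\times$ be a primitive cube root of unity, viewed as a central element of $\mathbf G(\mathbb A_f)$. Its Hecke action on $\mathrm{Sh}_C$ is defined over $K$. Since $\vartheta(z)=z^3/z^2=z$, it permutes the three components cyclically. Hence
$$Y=\mathrm{Sh}_{C\langle z\rangle}=\mathrm{Sh}_C/\langle z\rangle$$
is geometrically connected, and each geometric component of $\mathrm{Sh}_C$ maps isomorphically onto $Y_{\bar K}$. The natural map $\mathrm{Sh}_C\to Y\otimes_K\mathbb Q(\zeta_7)$ is therefore an isomorphism.

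The embedding $\mathbb Q(\zeta_7)\to\mathbb Q_2(\zeta_7)$ in Kato's theorem sends $K$ into $\mathbb Q_2$. His theorem now gives
$$Y\otimes_K\mathbb Q_2(\zeta_7)\cong X_{\rm Mum}\otimes_{\mathbb Q_2}\mathbb Q_2(\zeta_7).$$
Mumford's plane has no nontrivial geometric automorphism ([CS]; see [BK, Introduction]). So this isomorphism is unique. It is therefore Galois invariant and descends to $\mathbb Q_2$. For the same reason, $Y$ is the only $K$-model of $Y_{\mathbb C}$. Finally, $M(Y_{\mathbb C})=K$ by Proposition 5.1. ∎
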